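\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\gw}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\mathbf d}
\newcommand{\DD}{\mathcal D}
\newcommand{\Sc}{\mathcal S}
\newcommand{\disc}{\mathbb D}
\newcommand{\til}[1]{\widetilde{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[A zeroth order existence criterion]{A zeroth order criterion for the existence of Bismut Hermitian-Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any compact complex manifold, we show that an Aeppli class contains a Bismut Hermitian-Einstein metric exactly when the $1$-form potential of pluriclosed flow is bounded in $C^0$. The same holds for steady solitons, modulo automorphisms. We also show that if one global solution has bounded geometry, then so does every solution in its Aeppli class.
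\end{abstract}

\maketitle

\section{Introduction}

\subsection{Existence of Bismut Hermitian-Einstein metrics}

Let $(M^{2n},J)$ be a compact connected complex manifold. The pluriclosed flow of Streets and Tian \cite{ST1,ST3} evolves a Hermitian metric with $\del\delb\gw=0$ by $\del_t\gw=-\rho_B^{1,1}$, where $\rho_B$ is the Ricci form of the Bismut connection. Its fixed points are the \emph{Bismut Hermitian-Einstein} metrics, which are the non-K\"ahler counterparts of Calabi-Yau metrics. (On a compact manifold, $\rho_B^{1,1}=0$ implies $\rho_B=0$ \cite{Ye}.) A \emph{steady soliton} is a pluriclosed metric with $-\rho_B^{1,1}=L_V\gw$ for a real holomorphic vector field $V$.

Non-K\"ahler examples are constructed in \cite{S2,ALL,PR}. On the other hand, Garcia-Fernandez, Jordan and Streets \cite{GJS} showed that vanishing of $c_1$ does not suffice for existence. They proved convergence of the flow on Bismut-flat manifolds (see also \cite{Bar,Lau}), and Lee \cite{Lee1,Lee2} studied stability near a given soliton. Streets \cite{S4} recently proved convergence on K\"ahler manifolds with $c_1=0$. Without a flat or K\"ahler background, the available regularity theory \cite{S1,JS,GJS} needs control of the metric itself.

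For K\"ahler-Einstein metrics, Yau's estimates \cite{Yau} reduce existence to a $C^0$ bound for the potential, and all obstructions are concentrated in that bound. Chen and Cheng \cite{CC} made a similar reduction for constant scalar curvature. Our first theorem makes this reduction for the Bismut Hermitian-Einstein system.

We use the following distance on the set of metrics in an Aeppli class:
\begin{equation}\label{f:distance}
\dd(\gw^0,\gw^1)=\inf\int_0^1\sup_M|\alpha^s|_{g^s}\,ds .
\end{equation}
The infimum is over smooth paths of metrics $\gw^s$ and $(1,0)$-forms $\alpha^s$ with $\del_s\gw^s=\delb\alpha^s+\del\bar\alpha^s$. Metrics in different classes are at infinite distance.

\begin{thm}\label{t:existence}
Let $(M^{2n},J)$ be a compact complex manifold with $c_1(M)=0$ in $H^{1,1}_A(M,\mathbb R)$, and let $\gw_0$ be a pluriclosed metric. The solution $\gw_t$ to pluriclosed flow starting at $\gw_0$ exists for all $t\ge0$, and the following are equivalent.
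\begin{enumerate}
\item The Aeppli class $[\gw_0]$ contains a Bismut Hermitian-Einstein metric.
\item One can write $\gw_t=\gw_0+\delb\alpha_t+\del\bar\alpha_t$ with $\sup_{M\times[0,\infty)}|\alpha_t|_{g_0}<\infty$.
\item $\sup_t\dd(\gw_t,\gw_0)<\infty$.
\end{enumerate}
When they hold, $\gw_t$ converges smoothly to such a metric. Likewise, $[\gw_0]$ contains a steady soliton if and only if (2), or equivalently (3), holds for $\sigma_t^*\gw_t$ for some automorphisms $\sigma_t\in\Aut(M,J)$.
\end{thm}

\noindent The main content is that (3) produces a smooth solution. Condition (3) by itself gives no upper or lower bound for the metric, and no bound for its torsion. There is no symmetry assumption and no restriction on dimension.

One consequence concerns Perelman's functional $\lambda(\gw)$, the lowest eigenvalue of $-4\Delta_g+R-\frac1{12}|d^c\gw|^2$.

\begin{cor}\label{c:proper}
Suppose $c_1(M)=0$ in $H^{1,1}_A(M,\mathbb R)$. If some nonempty superlevel set of $\lambda$ in $[\gw_0]$ lies within bounded distance of the $\Aut(M,J)$-orbit of $\gw_0$, then $[\gw_0]$ contains a steady soliton.
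\end{cor}

\subsection{Long time behavior in an Aeppli class}

It is asked in \cite{GJS} what the flow does when there is no fixed point. The complex structure may jump in the limit, or the manifold may expand in some directions. Our second theorem says that, as long as the geometry stays bounded, it is enough to understand one solution in each class.

A family of Hermitian metrics has \emph{bounded geometry} if there are constants $\Lambda_j$ with the following property. For every member $h$, every point is the center of a holomorphic chart onto the unit ball in which $h$ and $h^{-1}$ have $C^j$ norm at most $\Lambda_j$, for all $j$. Below, $\Omega$ and $T$ denote the Chern curvature and torsion.

\begin{thm}\label{t:asymptotic}
Let $\til\gw_t$, $t\in[0,\infty)$, be a solution to pluriclosed flow with bounded geometry on a compact complex manifold. Then every solution $\gw_t$ with $[\gw_0]=[\til\gw_0]$ exists on $[0,\infty)$, has bounded geometry, and satisfies $C^{-1}\til g_t\le g_t\le C\til g_t$. Moreover, as $t\to\infty$, the following hold in every $C^k(\til g_t)$.
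\begin{enumerate}
\item If $\til g_t$ has bounded diameter, there are diffeomorphisms $\psi_t$ such that $\psi_t^*\gw_t-\til\gw_t\to0$ and $\psi_t^*J-J\to0$. The maps $\psi_t^{\pm1}$ are uniformly bounded in every $C^k(\til g_t)$.
\item If $\sup_M(|\Omega|+|\nabla T|+|T|^2)\to0$ along $\til g_t$, then $\gw_t-\til\gw_t\to0$.
\end{enumerate}
\end{thm}

\noindent There is no hypothesis on $c_1$ here. Taking $\til\gw_t$ to be a K\"ahler-Ricci flow recovers the smooth convergence in \cite[Theorems 1.2 and 1.3]{S4}. For K\"ahler-Ricci flow, independence of the infinite time singularity type from the initial metric was studied by Y.~Zhang \cite{Zh}.

\subsection{The a priori estimate}

Both theorems follow from one estimate.

\begin{thm}\label{t:apriori}
Let $\gw_t$, $t\in[0,\infty)$, solve pluriclosed flow on a compact complex manifold. Suppose $\{h_t\}$ is a family of pluriclosed metrics with bounded geometry and $\dd(\gw_t,h_t)\le L$ for all $t$. Then $C^{-1}h_t\le g_t\le Ch_t$, and $g_t$ is uniformly bounded in every $C^k(h_t)$. The bounds depend only on $n$, $L$, the bounded geometry constants, and the solution on $[0,2]$.
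\end{thm}

The estimates of \cite{S4} rest on a maximum principle for the $1$-form potential, which fails when the background has torsion. We replace it by three steps.

First, the flow does not increase $\dd$. This comes from a Bochner formula for the linearized flow (Proposition \ref{p:Bochner}). It is similar in form to \cite[Proposition 2.4]{S4}, and is a pointwise relative of Lee's linear stability theorem \cite{Lee1}.

Second, we bound the metric from below by a maximum principle on the space of holomorphic discs. The technique of extremal discs comes from OpenAI's proof of Kobayashi's canonical ampleness conjecture \cite{OAI}; see also \cite{LSWZ,QT}. From \cite{OAI} we take the comparison of a disc with its dilations, the boundary-unitary frames, and the K\"ahler case of the second variation formula. What we add is that the area of a disc solves an exact heat equation along pluriclosed flow, and that this forces the inequality $\mathrm{Area}(f)\ge c|f'(0)|^{2n+2}$ for discs of small area.

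Third, we bound the metric and torsion from above. We combine a logarithmic Harnack inequality in the style of \cite{BGL,Wang} with two tools used in \cite{S4}, namely the volume of a taming $2$-form and the dilaton measure.

We do not obtain an algebro-geometric stability condition equivalent to the conditions of Theorem \ref{t:existence}. Theorem \ref{t:asymptotic} does not describe classes in which no solution has bounded geometry.

\section{Contraction}

\subsection{Notation and known estimates}\label{ss:known}

We use the same letter for a background metric and its $(1,1)$-form. Write $\gw=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$, and set
\[
T_{ik\bar l}=\del_ig_{k\bar l}-\del_kg_{i\bar l},\qquad \theta_i=g^{k\bar l}T_{ik\bar l},\qquad \Delta=g^{i\bar j}\del_i\del_{\bar j},\qquad \square=\del_t-\Delta .
\]
The flow has the two equivalent forms \cite{ST1}
\begin{equation}\label{f:flow}
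\del_tg_{i\bar j}=\del_i\del_{\bar j}\log\det g-\del_{\bar j}\theta_i-\del_i\bar\theta_{\bar j}=-S_{i\bar j}+Q_{i\bar j}.
\end{equation}
Here $S$ is the second Chern-Ricci tensor and $Q(Y,\bar Y)=|\iota_YT|^2$. The second form is strictly parabolic. Let $P_{r,t}$ be the solution operator of $\square v=0$ from time $r$ to time $t$, and let $\rho(\nu)$ be the Ricci form of a volume form $\nu$. We use the following known facts, none of which needs a K\"ahler background.

\smallskip\noindent
\textbf{(A)} \cite[Lemmas 6.1, 6.2]{S1} For a fixed volume form $\nu$ and Hermitian metric $h$,
\[
\square\log\frac{dV_g}{\nu}=|T|^2-\tr_g\rho(\nu),\qquad \square\log\tr_gh\le C\tr_gh,
\]
where $C$ depends on the curvature of $h$.

\smallskip\noindent
\textbf{(B)} \cite[\S5]{GJS}, \cite{JS} Let $k$ be a pluriclosed metric. Let $b$ be a $(2,0)$-form with $db=\del k-\del\gw$ at some time, evolved by $\del_tb=-\rho_B^{2,0}$. The trace of the associated generalized metric,
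\[
w=\tr_kg+\tr_gk+k^{i\bar j}g^{p\bar q}b_{ip}\overline{b_{jq}},
\]
satisfies $\square\log w\le C\tr_gk$. If $w$ is bounded on $M\times[t_1,t_2)$, then all derivatives of $g$ are bounded on $M\times[t_1+\delta,t_2)$. The constants depend only on $\delta$, the bound for $w$, and the bounded geometry constants of $k$.

\smallskip\noindent
\textbf{(C)} \cite{S3}, in the form given in \cite[\S2]{S4}. Half the weighted scalar curvature of $(g,\phi)$ is
\[
\Sc(\phi)=\tr_g\rho(e^{-2\phi}dV_g)-|\theta-\del\phi|^2 .
\]
If $\phi$ solves the dilaton flow $\square\phi=\frac12|T|^2$, then $\square\Sc(\phi)\ge0$, and for every smooth $u$,
\[
\frac d{dt}\int_Mu\,e^{-\phi}dV_g=\int_M\big(\square u-\Sc(\phi)u\big)e^{-\phi}dV_g .
\]

For a $(1,0)$-form $\gamma$, put $\DD\gamma=\sqrt{-1}(\del\bar\gamma-\delb\gamma)$. Its components are $\del_{\bar j}\gamma_i+\del_i\bar\gamma_{\bar j}$. We write the paths in \eqref{f:distance} as $\del_s\gw^s=\DD\gamma^s$, which only multiplies $\alpha^s$ by $\sqrt{-1}$. By Hodge theory for Aeppli cohomology \cite{Sch}, $\DD$ has closed image in $C^\infty$ and a continuous right inverse on that image. Along a straight segment $g^s\ge(1-s)g^0$, so
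\begin{equation}\label{f:segment}
\dd(\gw,\gw+\DD\gamma)\le2\sup_M|\gamma|_g\qquad\text{whenever }\gw+\DD\gamma>0.
\end{equation}

\subsection{The linearized flow}

Along a solution, with Chern connection $\nabla$, consider the linear parabolic system
\begin{equation}\label{f:linear}
\del_t\gamma_i=g^{k\bar l}\nabla_k\nabla_{\bar l}\gamma_i+T_{ik\bar l}\,g^{k\bar q}g^{p\bar l}\nabla_p\bar\gamma_{\bar q}.
\end{equation}

\begin{prop}\label{p:Bochner}
If $\gamma$ solves \eqref{f:linear}, then $\DD\gamma$ solves the linearization of pluriclosed flow. With $Y^i=g^{i\bar j}\bar\gamma_{\bar j}$, we have
\begin{equation}\label{f:Bochner}
\square|\gamma|^2=-|\delb Y|^2-\big|\DD\gamma-(L_Y\gw)^{1,1}\big|^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $E_{i\bar j}=\del_{\bar j}\gamma_i$, so that $\eta=\DD\gamma$ has components $E+E^*$. Raise indices by $E^{k\bar l}=g^{k\bar q}g^{p\bar l}E_{p\bar q}$. Locally, \eqref{f:flow} reads $\del_t\gw=\DD(\frac12\del\log\det g-\theta)$. The variation of this $1$-form in the direction $\eta$ is
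\[
\tfrac12\del_i\tr\eta-g^{k\bar l}(\del_iE_{k\bar l}-\del_kE_{i\bar l})+T_{ik\bar l}\eta^{k\bar l}.
\]
Add $\sqrt{-1}\,\del_i\im\tr E$, which lies in the kernel of $\DD$. The first term becomes
\[
\del_i\tr E=g^{k\bar l}\del_iE_{k\bar l}-E^{k\bar l}\del_ig_{k\bar l}.
\]
The sum is then
\[
g^{k\bar l}\del_kE_{i\bar l}-E^{k\bar l}\del_kg_{i\bar l}+T_{ik\bar l}(E^*)^{k\bar l},
\]
which is the right side of \eqref{f:linear}. This proves the first claim.

Now compute $\square|\gamma|^2$ using $\del_tg=-S+Q$. The term $S$ cancels against the commutator of $\nabla_k$ and $\nabla_{\bar l}$, leaving
\[
\square|\gamma|^2=-|\nabla^{1,0}\gamma|^2-|E|^2-|\iota_YT|^2+2\re\langle\iota_YT,E\rangle=-|\delb Y|^2-|E-\iota_YT|^2 .
\]
The components of $(L_Y\gw)^{1,1}$ are $Y^i\del_ig_{k\bar l}+g_{i\bar l}\del_kY^i=(\iota_YT+E^*)_{k\bar l}$. This gives \eqref{f:Bochner}.
\end{proof}

\begin{cor}\label{c:contraction}
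Let $\gw^s_0$, $s\in[0,1]$, be a path with $\del_s\gw_0^s=\DD\gamma_0^s$. Suppose all the solutions $\gw^s_t$ exist on $[0,T)$, and let $\gamma^s_t$ solve \eqref{f:linear} along $\gw^s_t$. Then $\del_s\gw_t^s=\DD\gamma^s_t$, and $\sup_M|\gamma_t^s|_{g_t^s}$ is nonincreasing in $t$.
\end{cor}

\begin{proof}
The pluriclosed forms $\del_s\gw^s_t$ and $\DD\gamma^s_t$ solve the same linear parabolic system with the same initial value. The second claim follows from \eqref{f:Bochner} and the maximum principle.
\end{proof}

\begin{cor}\label{c:Harnack}
For a positive smooth function $v$, points $x,y\in M$ and times $r<t$,
\[
P_{r,t}(\log v)(x)\le\log(P_{r,t}v)(y)+C_n\frac{d_{g_t}(x,y)^2}{t-r}.
\]
\end{cor}

\begin{proof}
If $u$ is real and $\square u=0$, the computation above shows that $\sqrt{-1}\,\del u$ solves \eqref{f:linear}. Hence $|\del P_{r,t}u|^2\le P_{r,t}|\del u|^2$ for every real function $u$.

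Let $c:[r,t]\to M$ be a minimizing $g_t$-geodesic from $x$ to $y$, and let $u_q=\log P_{r,q}v$. Since $\square u=|\del u|^2$,
\[
\frac d{dq}(P_{q,t}u_q)(c(q))=P_{q,t}|\del u_q|^2+d(P_{q,t}u_q)(\dot c)\ge-C_n|\dot c|^2 .
\]
Integrate from $r$ to $t$.
\end{proof}

\subsection{Areas of holomorphic discs}

A \emph{disc} is a holomorphic map $f$ from the open unit disc $\disc$ to $M$. Set $f_r(z)=f(rz)$ and
\[
A_g(f)=\int_\disc f^*\gw=2\int_\disc|f'|_g^2\,dx\,dy .
\]
If $h$ has bounded geometry, the mean value inequality \cite[\S4.3]{MS} gives uniform constants $\eps_h$ and $C$ such that
\begin{equation}\label{f:meanvalue}
A_h(f)\le\eps_h\quad\Longrightarrow\quad|f'(0)|_h^2\le CA_h(f).
\end{equation}

\begin{lemma}\label{l:area}
Suppose $\dd(\gw,\gw')\le L$.
\begin{enumerate}
\item For every disc $f$ and $0<r<1$,
\[
A_g(f_r)^{1/2}\le A_{g'}(f_{\sqrt r})^{1/2}+8L|\log r|^{-1/2}.
\]
In particular, $\dd(\gw,\gw')=0$ only if $\gw=\gw'$.
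\item Suppose $g'\ge\Lambda^{-1}h$, where $h$ has bounded geometry. Then there are $\eps_0,R_0>0$, depending only on $L$, $\Lambda$ and the bounded geometry constants, such that
\begin{equation}\label{f:threshold}
A_g(f)\le\eps_0\quad\Longrightarrow\quad|f'(0)|_h\le R_0 .
\end{equation}
\item If $g$ and $g'$ both have bounded geometry, they are uniformly equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ equal $1$ for $|z|\le r$, vanish for $|z|\ge\sqrt r$, and be linear in $\log|z|$ in between. Then $\|\nabla\chi\|^2_{L^2}=4\pi/|\log r|$. Along a path, let $a(s)=\int\chi^2f^*\gw^s$. Since $\del_s|f'|^2=2\re\del_{\bar z}(\gamma^s(f'))$, integration by parts and Cauchy-Schwarz give
\[
|\del_s\sqrt a|\le2\sup_M|\gamma^s|_{g^s}\,\|\nabla\chi\|_{L^2}.
\]
This proves the inequality in (1). If $L=0$, letting $r\to1$ shows that all discs have the same area for $g$ and $g'$.

For (2), apply (1) with the metrics exchanged. Choose $\eps_0$ and $r$ so small that $A_h(f_r)\le\eps_h$, and use \eqref{f:meanvalue}. For (3), apply (2) with $h=g'$ to small linear discs in the charts of $g$, and then exchange the metrics.
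\end{proof}

\begin{lemma}\label{l:distance}
Suppose $h$ has bounded geometry, $\dd(\gw,h)\le L$, and $g\le\Lambda h$ with $\Lambda\ge2$. For every $\eps>0$ there is $C_\eps$, independent of $\Lambda$, such that
\[
d_g(p,q)^2\le C_\eps+\eps\log\Lambda
\]
for all $p,q$ in the ball $B_{1/8}$ of a chart of $h$.
\end{lemma}

\begin{proof}
Work on the complex line through $p$ and $q$, and let $u$ be the restriction of $d_g(p,\cdot)$. Then $|\nabla u|^2\le Cg_{z\bar z}\le C\Lambda$. By Lemma \ref{l:area}(1), the Dirichlet energy of $u$ is at most $C$ on the disc $D_{1/2}(p)$. For small $r$ it is at most $C/|\log r|$ on $D_r(p)$ and $D_r(q)$.

The difference between $u(q)$ and the mean of $u$ on $D_r(q)$ is at most
\[
C\int_{D_r(q)}\frac{|\nabla u|}{|z-q|}\le C+C\Big(\frac{\log\Lambda}{|\log r|}\Big)^{1/2}.
\]
Here we used the pointwise bound for $|z-q|\le r\Lambda^{-1/2}$ and Cauchy-Schwarz elsewhere. The same estimate holds at $p$. By the Poincar\'e inequality on $D_{1/2}(p)$, the two means differ by at most $C/r$. Now fix $r$ small in terms of $\eps$.
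\end{proof}

\section{A lower bound from extremal discs}

\begin{prop}\label{p:lower}
Let $g_t$ solve pluriclosed flow on $[0,T)$, where $T\le\tau<\infty$. Let $h$ have bounded geometry, and suppose \eqref{f:threshold} holds for every $g_t$. Then $g_t\ge ch$ on $[\delta,T)$. The constant $c>0$ depends only on $n,\delta,\tau,\eps_0,R_0$ and the bounded geometry constants.
\end{prop}

We keep these hypotheses until the proposition is proved, and write $A_t=A_{g_t}$ and $N=n+1$. Applying \eqref{f:threshold} to subdiscs gives $(1-|z|)|f'(z)|_h\le R_0$ whenever $A_t(f)\le\eps_0$. So these discs form a normal family. By Fatou's lemma, $A_t(f)$ is lower semicontinuous in $(f,t)$.

\subsection{The heat equation for area}

\begin{lemma}\label{l:variation}
Fix $t$. Let $f$ be a disc of finite area with $A_t(f)-A_t(f_r)\le C(1-r)$. Then $f$ is continuous on $\overline\disc$, and $f'$ has $L^2$ boundary values. There is a holomorphic frame $X_1,\dots,X_n$ of $f^*T^{1,0}M$, continuous on $\overline\disc$ and $g_t$-unitary on $\del\disc$.

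Moreover, there are holomorphic families of discs $f^j_\zeta$ with $f^j_0=f$, $f^j_\zeta(0)=f(0)$ and $\del_\zeta f^j_\zeta|_{\zeta=0}=zX_j$. The operator $\mathcal L\Psi=\sum_j\del_\zeta\del_{\bar\zeta}\Psi(f^j_\zeta)|_{\zeta=0}$ satisfies
\begin{equation}\label{f:discheat}
\mathcal LA_t=\del_tA_t(f)+2\pi n,\qquad \mathcal L\oint v\circ f\,d\vartheta=\oint(\Delta v)\circ f\,d\vartheta\quad(v\in C^\infty(M)).
\end{equation}
\end{lemma}

\begin{proof}
Applying \eqref{f:meanvalue} to subdiscs near the boundary gives $|f'(z)|\le C(1-|z|)^{-1/2}$. So $f$ is continuous on $\overline\disc$.

By Forstneri\v c's theorem \cite[Theorem 1.2]{For}, the graph of such a map has a neighborhood in $\mathbb C\times M$ that is biholomorphic, by a map preserving the first coordinate, to an open subset of $\mathbb C\times\mathbb C^n$. Thus $f(z)=\Phi(z,u(z))$, where $\Phi$ is holomorphic near the graph of $u$ and locally biholomorphic in its second variable. The $L^2$ norm of $u'$ on $|z|=r$ increases with $r$, so the hypothesis shows that $u'$ lies in the Hardy space $H^2$.

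The Gram matrix $\mathsf M$ of the coordinate frame along $\del\disc$ therefore lies in $W^{1,2}(S^1)$. Take an orthonormal basis $y_1,\dots,y_n$ of $H^2\ominus zH^2$ for the inner product weighted by $\mathsf M$. By the Wiener-Masani factorization \cite{WM}, the $y_j$ are bounded, pointwise independent in $\disc$, and $\mathsf M$-orthonormal almost everywhere on $\del\disc$.

Their regularity follows as in \cite[Proposition 4.2]{OAI}. Let $\Pi$ be the Hardy projection, and let a subscript $\vartheta$ denote rotation. For $y=y_j$ the function $\Pi(\mathsf My)$ is constant, so
\[
\Pi\big(\mathsf M(y_\vartheta-y)\big)=\Pi\big((\mathsf M-\mathsf M_\vartheta)y_\vartheta\big).
\]
Positivity of $\mathsf M$ gives $\|y_\vartheta-y\|_{L^2}\le C|\vartheta|$. Hence $y_j'\in H^2$, and $y_j$ is continuous on $\overline\disc$. Put $X_j=\del_u\Phi\cdot y_j$ and $f^j_\zeta=\Phi(z,u+\zeta zy_j)$. Both functionals in \eqref{f:discheat} are smooth in $\zeta$. The second identity follows because $zX_j$ is unitary on $\del\disc$.

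For the first identity, pull $\gw$ back by $(z,\zeta)\mapsto f^j_\zeta(z)$. The pullback is $\del\delb$-closed, which at $\zeta=0$ says that
\[
\del_\zeta\del_{\bar\zeta}|(f^j_\zeta)'|^2=\del_z\del_{\bar z}|zX_j|^2-2\re\del_{\bar z}\big(|z|^2T(f',X_j,\bar X_j)\big).
\]
Let $\mathsf H$ be the Gram matrix of the frame $X_j$ on $\overline\disc$. By \eqref{f:flow},
\[
\del_t|f'|^2=\del_z\del_{\bar z}\log\det\mathsf H-2\re\del_{\bar z}\big(\theta(f')\big).
\]
Sum the first equation over $j$, subtract the second, and integrate over $|z|<r$. As $r\to1$ we have $\mathsf H\to I$ uniformly, while $f'$ and $\del_r\mathsf H$ stay bounded in $L^2$ on circles. So the boundary terms involving $T$ and $\theta$ cancel in the limit, and
\[
\mathcal LA_t-\del_tA_t(f)=\lim_{r\to1}\frac r2\oint\del_r\big(r^2\tr\mathsf H-\log\det\mathsf H\big)\,d\vartheta=2\pi n .\qedhere
\]
\end{proof}

\subsection{Two maximum principles}

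\begin{lemma}\label{l:Holder}
If $A_t(f)\le\eps_0$, then $t\,|f'(0)|_h^{2N}\le CA_t(f)$, where $C=R_0^{2N}\max\{\tau/\eps_0,1\}$.
\end{lemma}

\begin{proof}
Fix $T'<T$. We maximize $\Theta=t|f'(0)|_h^{2N}/A_t(f)$ over $t\le T'$ and nonconstant discs with $A_t(f)\le\eps_0$. By \eqref{f:meanvalue} and \eqref{f:threshold}, we have $\Theta\le C_{T'}\,t\,|f'(0)|_h^{2n}$. So $t$ and $|f'(0)|_h$ stay away from zero along a maximizing sequence, and the maximum is attained at some $(f,t)$.

Write $A=A_t(f)$. If $A=\eps_0$ we are done, so suppose $A<\eps_0$. Comparison with earlier times gives $\del_tA_t(f)\le A/t$. Comparison with $f_r$ gives $A_t(f_r)\ge r^{2N}A$. Hence Lemma \ref{l:variation} applies, and letting $r\to1$ gives
\[
\oint|f'|_{g_t}^2\,d\vartheta\le NA .
\]
Write $f'=\sum c_jX_j$ with $c_j\in H^2$. Then $\sum|c_j(0)|^2\le NA/2\pi$.

We have $(f^j_\zeta)'(0)=f'(0)+\zeta X_j(0)$ in the fixed vector space $T^{1,0}_{f(0)}M$. So $\log|(f^j_\zeta)'(0)|_h^2$ is subharmonic in $\zeta$. Its $\zeta$-derivative at $0$ is
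\[
p_j=\langle X_j(0),f'(0)\rangle_h/|f'(0)|_h^2 .
\]
Since $\sum c_j(0)p_j=1$, Cauchy-Schwarz gives $\sum|p_j|^2\ge2\pi/(NA)$.

By maximality, $\del_\zeta\log A_t(f^j_\zeta)=Np_j$ at $\zeta=0$, and $\mathcal L\log A_t\ge0$. With \eqref{f:discheat} this gives
\[
\del_tA_t(f)+2\pi n\ge AN^2\sum_j|p_j|^2\ge2\pi N .
\]
Thus $A/t\ge2\pi$, and $\Theta\le R_0^{2N}/2\pi$.
\end{proof}

We deduce an estimate at the boundary. Let $t\ge\delta/2$ and $A_t(f)\le\eps_0$. Apply Lemma \ref{l:Holder} to the subdisc of radius $1-r$ centered at $re^{i\vartheta}$. A given point lies in these subdiscs for a set of $\vartheta$ of measure at most $C(1-r)$. Therefore
\[
\oint\big((1-r)|f'(re^{i\vartheta})|_h\big)^{2N}d\vartheta\le C(1-r)A_t(f).
\]
By H\"older's inequality and integration in $r$, the disc $f$ has radial limits almost everywhere, and
\begin{equation}\label{f:tail}
\oint d_h\big(f(e^{i\vartheta}),f(re^{i\vartheta})\big)\,d\vartheta\le C\big((1-r)A_t(f)\big)^{1/2N},\qquad0\le r<1 .
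\end{equation}

\begin{lemma}\label{l:exit}
Let $\psi$ be smooth, with $0\le\psi\le1$ and $|d\psi|_h\le\Lambda$. There is $\tau_1>0$, depending only on $\Lambda$ and the data of Proposition \ref{p:lower}, such that
\[
|P_{t_0,t}\psi-\psi|\le\tfrac14\qquad\text{whenever }\delta/2\le t_0\le t\le t_0+\tau_1,\ t<T .
\]
\end{lemma}

\begin{proof}
Let $v_t=P_{t_0,t}\psi$. Fix $x\in M$ and $T'<T$. For $t\in[t_0,T']$ and discs with $f(0)=x$ and $A_t(f)\le\eps_0$, set
\[
\Xi(f,t)=\frac1{2\pi}\oint v_t\circ f\,d\vartheta-KA_t(f)-(2\pi n+1)K(t-t_0).
\]
By \eqref{f:tail} with $r=0$, we can choose a uniform $K\ge2/\eps_0$ such that $\Xi(\cdot,t_0)\le\psi(x)+\frac18$. Also by \eqref{f:tail}, the boundary integral is continuous under locally uniform convergence. So $\Xi$ attains its maximum at some $(f,t)$. The maximum is nonnegative, hence $A_t(f)\le1/K<\eps_0$.

Suppose $t>t_0$. Comparison with $f_r$ and Cauchy-Schwarz give
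\[
A_t(f)-A_t(f_r)\le C_t\oint\!\!\int_r^1|f'|\,d\varrho\,d\vartheta\le C_t(1-r)^{1/2}\big(A_t(f)-A_t(f_r)\big)^{1/2}
\]
for $r\ge\frac12$. Thus Lemma \ref{l:variation} applies, and $0\le\del_t\Xi-\mathcal L\Xi=-K$. This is impossible, so the maximum occurs at $t_0$.

Evaluating $\Xi$ on the constant disc now gives
\[
v_t(x)\le\psi(x)+\tfrac18+(2\pi n+1)K(t-t_0).
\]
The same argument for $1-\psi$ gives the lower bound.
\end{proof}

\subsection{Main proof}

\begin{proof}[Proof of Proposition \ref{p:lower}]
Let $t_0\ge\delta/2$, and let $t_1<T$ satisfy $t_0<t_1\le t_0+\tau_1$. Solve $\square u=\tr_gh$ with $u(t_0)=0$. Let $U$ be the maximum of $u$ on $M\times[t_0,t_1]$, attained at $(x,t)$.

In the chart centered at $x$ we have $\square(u+C|z|^2)\le0$ for a uniform $C$. Choose a cutoff $\psi$ with $\psi(x)=0$ and $\psi=1$ outside $B_{1/2}$, and let $v=P_{t_0,\cdot}\psi$. By Lemma \ref{l:exit},
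\[
u+C|z|^2\le C+\tfrac43Uv
\]
on the parabolic boundary of $B_{3/4}\times[t_0,t_1]$, and hence inside. At $(x,t)$ this gives $U\le C+U/3$. So $0\le u\le C$.

By (A), for a uniform $C_1$,
\[
\square\Big(\log\big((t-t_0)\tr_gh\big)-C_1u\Big)\le\frac1{t-t_0}-\tr_gh .
\]
The maximum principle gives $(t-t_0)\tr_gh\le e^{C_1U}$. For $t_1\ge\delta$, take $t_0=t_1-\min\{\tau_1,\delta/2\}$.
\end{proof}

\begin{cor}\label{c:time}
Two solutions starting in the same Aeppli class have the same maximal existence time. The distance between them is nonincreasing.
\end{cor}

\begin{proof}
Join the initial metrics by a path, and let $T(s)$ be the maximal existence time of $\gw^s_t$. This function is lower semicontinuous, so it has a minimum $T=T(s_0)$. Suppose $T<T(0)$.

By Corollary \ref{c:contraction}, $\dd(\gw^{s_0}_t,\gw^0_t)$ is bounded on $[0,T)$. Since $g^0_t$ is smooth on $[0,T]$, Lemma \ref{l:area}(2) gives \eqref{f:threshold} for $g^{s_0}_t$. Proposition \ref{p:lower} then bounds $g_t^{s_0}$ from below. Now (B), with $k=\gw_0^{s_0}$ and $b=0$ initially, bounds $w$ and all derivatives of the metric. The solution extends past $T$, a contradiction.

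Thus $T(s)\ge T(0)$ for all $s$. Reversing the path gives $T(1)=T(0)$. The last claim follows from Corollary \ref{c:contraction}.
\end{proof}

\section{Proof of Theorem \ref{t:apriori}}

In this section, constants depend only on the data listed in Theorem \ref{t:apriori}.

\subsection{Lower bound and local volume bound}

By the short time theory \cite{ST2}, there is $\tau\in(0,1]$ such that the flow starting at any $h_r$ exists for time $\tau$, with bounded geometry in the charts of $h_r$. For $t\ge\tau$, let $k_t$ be the result of flowing $h_{t-\tau}$ for time $\tau$.

For a metric $k$ of bounded geometry and $x\in M$, a \emph{weight at $x$} is a smooth function $\chi>0$ such that
\[
\chi\ge c\ \text{ on the chart centered at }x,\qquad\int_M\chi\,dV_k\le C,\qquad|d\chi|_k+|\del\delb\chi|_k\le C\chi .
\]
Smoothing $e^{-\kappa d_k(x,\cdot)}$ for large $\kappa$ gives weights with uniform constants.

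\begin{lemma}\label{l:volume}
The following hold.
\begin{enumerate}
\item The metrics $h_r$ and $h_t$ are uniformly equivalent for $|t-r|\le1$, and $g_t\ge ch_t$.
\item For $t\ge\tau$ there is a $(2,0)$-form $b$ with $db=\del k_t-\del\gw_t$ such that the function $w$ of (B), formed with $k=k_t$, satisfies
\[
\int_M\chi\sqrt w\,\sqrt{dV_k\,dV_{g_t}}\le C\qquad\text{for every weight }\chi .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $r\le t\le r+\tau$, the flow of $h_r$ for time $t-r$ is within distance $2L$ of $h_t$, by Corollary \ref{c:time}. So Lemma \ref{l:area}(3) gives the equivalence in (1).

Let $t\ge\tau$. Join $h_{t-\tau}$ to $\gw_{t-\tau}$ by a path of length at most $L+1$, and flow the path for time $\tau$. We obtain a path $\gw^s$ from $k=k_t$ to $\gw_t$, with $\del_s\gw^s=\DD\gamma^s$ and length at most $L+1$. Lemma \ref{l:area}(2) and Proposition \ref{p:lower} apply to each of these flows, so $g^s\ge ck$ for all $s$. The case $s=1$ completes (1), since there is nothing to prove for $t\le\tau$.

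Put $\xi^s=\sqrt{-1}(\bar\gamma^s-\gamma^s)$ and $F_s=k+\int_0^sd\xi^{s'}ds'$. Then $F_s=\gw^s+b_s+\bar b_s$ for a $(2,0)$-form $b_s$, and $dF_s=dk$. As in \cite[Lemma 2.2]{S4}, the form $F_s^n$ is comparable to $\sum_{j\ge0}|b_s^j|^2_{g^s}\,dV_{g^s}$. Every power of $F_s$ has $g^s$-norm at most $C\sum_j|b_s^j|^2_{g^s}$.

Since $g^s\ge ck$, we have $|dk|_{g^s}\le C$ and $|d\chi|_{g^s}\le C\chi$. Stokes' theorem therefore gives
\[
\Big|\frac d{ds}\int_M\chi F_s^n\Big|=n\Big|\int_M\xi^s\wedge d(\chi F_s^{n-1})\Big|\le C\sup_M|\gamma^s|_{g^s}\int_M\chi F_s^n .
\]
Hence $\int\chi F_1^n\le C$.

Take $b=b_1$. The lower bound for $g_t$ gives $\tr_kg_t\,dV_k\le C\,dV_{g_t}$. So
\[
w\,dV_k\le C(1+|b|_{g_t}^2)\,dV_{g_t}\le CF_1^n .
\]
Also $dV_{g_t}\le CF_1^n$, and (2) follows.
\end{proof}

\subsection{An averaged dilaton}

Interpolate $\log dV_{h_j}$, $j\in\mathbb N$, smoothly in time. This gives volume forms $\nu_t$ comparable to $dV_{h_t}$, with $|\del_t\log\nu_t|+|\rho(\nu_t)|_{h_t}\le C$. Put $\ell=\log(dV_{g_t}/\nu_t)$. By (A) and Lemma \ref{l:volume}(1),
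\begin{equation}\label{f:ell}
\ell\ge-C,\qquad\big|\square\ell-|T|^2\big|\le C .
\end{equation}
Fix $t^*<\infty$ and let
\[
B=1+\max_{M\times[0,t^*]}|\ell| .
\]
Then $g_t\le Ce^Bh_t$ for $t\le t^*$. We must bound $B$ independently of $t^*$. Let $\delta\in(0,\frac12)$ be a constant to be chosen. Constants without a subscript are independent of $\delta$.

\begin{lemma}\label{l:dilaton}
For each $t_1\le t^*$ there is a solution $\phi$ of the dilaton flow on $[t_1,t_1+1]$ with
\[
|\phi-\tfrac12\ell|\le C(1+\delta B),\qquad\Sc(\phi)\ge-CB/\delta .
\]
\end{lemma}

\begin{proof}
Let $\phi^r$ solve the dilaton flow for $t\ge r$, with $\phi^r(r)=\frac12\ell(r)$. By \eqref{f:ell}, $|\phi^r-\frac12\ell|\le C(t-r)$. If $t_1\le\delta B$, take $\phi=\phi^0$ and use (C).

Otherwise, let $\phi$ be the average of $\phi^r$ over $r\in I=[t_1-\delta B,t_1]$. The first estimate is clear. Put $a=\theta-\frac12\del\ell$. At time $r$ we have $\Sc(\phi^r)\ge-C-|a|^2$. Since $\Sc$ is concave in $\phi$, fact (C) gives
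\[
\Sc(\phi)(t_1)\ge-C-\frac1{\delta B}\int_IP_{r,t_1}|a|^2\,dr .
\]
On $[0,t^*]$ we have $1\le2B-\ell\le3B$. So by \eqref{f:ell},
\[
\square(2B-\ell)^2\le-2|T|^2-2|\del\ell|^2+CB\le-c|a|^2+CB .
\]
Duhamel's formula gives $\int_IP_{r,t_1}|a|^2dr\le CB^2$. This proves the second estimate at $t_1$, and it persists by (C).
\end{proof}

\subsection{Main proof}

\begin{proof}[Proof of Theorem \ref{t:apriori}]
Let $t_1\ge\tau$, and let $t\in[t_1+\delta^2,t_1+2\delta^2]$ with $t\le t^*$. Take $k=k_{t_1}$ and the form $b$ of Lemma \ref{l:volume} at time $t_1$. Evolve $b$ as in (B). We claim that
\begin{equation}\label{f:wbound}
\log w(\cdot,t)\le C_\delta+C\delta B .
\end{equation}

Fix $x\in M$ and a weight $\chi$ at $x$. Let $v=P_{t_1,\cdot}\big(w(t_1)^{1/4}\big)$. Since $g\ge ck$,
\[
\square(\chi v^2)=-v^2\Delta\chi-4v\re\langle\del\chi,\del v\rangle-2\chi|\del v|^2\le C\chi v^2 .
\]
Take $\phi$ from Lemma \ref{l:dilaton}, and set $dm=e^{-\phi}dV_g=e^{\ell/2-\phi}\sqrt{\nu\,dV_g}$. By (C) and Lemma \ref{l:volume}(2),
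\[
\int_M\chi v^2\,dm_t\le e^{C+C\delta B}\int_M\chi\sqrt w\,dm_{t_1}\le e^{C+C\delta B}.
\]
Also $dm_t\ge e^{-C-C\delta B}\nu_t$. So a ball of small fixed $h_t$-radius about $x$ contains a point $y$ with
\[
\log v(y,t)\le C+C\delta B .
\]
Lemma \ref{l:distance}, with $\eps=\delta^3$, gives $d_{g_t}(x,y)^2\le C_\delta+\delta^3B$. By (B) we have $\square\log w\le C$. Corollary \ref{c:Harnack} now yields
\[
\tfrac14\log w(x,t)\le C+P_{t_1,t}\big(\log w(t_1)^{1/4}\big)(x)\le C+\log v(y,t)+C\delta^{-2}d_{g_t}(x,y)^2 .
\]
This proves \eqref{f:wbound}.

We have $-C\le\ell\le n\log w+C$, and every $t\in[2,t^*]$ is covered by some choice of $t_1$. Hence $B\le C_\delta+C\delta B$. Fixing $\delta$ small bounds $B$ independently of $t^*$.

Now \eqref{f:wbound} bounds $w$ on each interval $[t_1+\delta^2,t_1+2\delta^2]$. By (B), all derivatives of $g$ are bounded in the charts of $k_{t_1}$ at the end of the interval. Since $k_{t_1}$ and $h_t$ are uniformly equivalent, Cauchy's estimates for the transition maps transfer these bounds to the charts of $h_t$.
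\end{proof}

\section{Proof of Theorem \ref{t:asymptotic}}

\subsection{Decay of the linearized flow}

\begin{lemma}\label{l:decay}
Let $g_t$, $t\ge0$, be a solution with bounded geometry and bounded diameter. Let $\gamma$ solve \eqref{f:linear}, and put $Z=\frac12(Y+\bar Y)$. Then $Z$ is bounded in every $C^k(g_t)$, and in these norms
\[
\DD\gamma-L_Z\gw\to0,\qquad L_ZJ\to0\qquad\text{as }t\to\infty .
\]
\end{lemma}

\begin{proof}
The function $\mu(t)=\max_M|\gamma|^2$ decreases to a limit. Schauder estimates bound all derivatives of $\gamma$.

On $M\times[t-1,t+1]$, the function $u=\mu(t-1)-|\gamma|^2$ is nonnegative and satisfies $\square u\ge0$. Its minimum at time $t+1$ tends to zero. The weak Harnack inequality holds with a uniform constant, because the geometry and diameter are bounded. Together with the derivative bounds, it shows that $u\to0$ smoothly on $M\times[t-\frac12,t+\frac12]$.

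By \eqref{f:Bochner}, $\delb Y$ and $\DD\gamma-(L_Y\gw)^{1,1}$ tend to zero. By interpolation, so do their derivatives. The real part of the second tensor is the $(1,1)$-part of $\DD\gamma-L_Z\gw$. The other components of $L_Z\gw$, and the tensor $L_ZJ$, are real linear expressions in $\delb Y$.
\end{proof}

\subsection{Main proof}

\begin{proof}[Proof of Theorem \ref{t:asymptotic}]
Join $\til\gw_0$ to $\gw_0$ by a segment. By Corollary \ref{c:time}, all the solutions $\gw^s_t$ are global. By Corollary \ref{c:contraction}, $\del_s\gw^s_t=\DD\gamma^s_t$ with $|\gamma^s_t|\le L$ for a fixed $L$. Theorem \ref{t:apriori}, with $h_t=\til\gw_t$, gives uniform equivalence and bounded geometry, uniformly in $s$. Schauder estimates then bound all derivatives of $\gamma^s_t$.

For (1), define diffeomorphisms by $\psi^0_t=\mathrm{id}$ and $\del_s\psi^s_t=-Z^s_t\circ\psi_t^s$. These maps and their inverses have uniform $C^k$ bounds, and
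\[
\del_s(\psi^*\gw)=\psi^*(\DD\gamma-L_Z\gw),\qquad\del_s(\psi^*J)=-\psi^*(L_ZJ).
\]
Integrate in $s$. Lemma \ref{l:decay} and dominated convergence prove (1), with $\psi_t=\psi_t^1$.

For (2), set
\[
\mathcal K(s,t)=\sup_M\big(|\Omega|+|\nabla T|+|T|^2\big)(g^s_t),\qquad m(s)=\limsup_{t\to\infty}\mathcal K(s,t).
\]
The functions $\mathcal K(\cdot,t)$ are uniformly Lipschitz, so $m$ is Lipschitz.

Suppose $\mathcal K(s,\cdot)\le\kappa$ on $[t-\kappa^{-1},t]$. Rescale so that $\kappa=1$. The derivative estimates of \cite[\S7]{ST2} and the usual Bernstein estimates for \eqref{f:linear} apply, and neither involves the injectivity radius. Scaling back gives
\begin{equation}\label{f:Bernstein}
|\nabla^j\gamma^s_t|\le C_jL\kappa^{j/2},\qquad\text{and hence}\qquad|\del_s\mathcal K(s,t)|\le CL\kappa^{3/2}.
\end{equation}
Given $\kappa>m(s_0)$, this holds for all $s$ near $s_0$ and all large $t$. Therefore $|m'|\le CLm^{3/2}$ almost everywhere. Since $m(0)=0$, we get $m\equiv0$.

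Then \eqref{f:Bernstein} shows that $\del_s\gw^s_t=\DD\gamma_t^s$ tends to zero with all derivatives. Integrating in $s$ proves (2).
\end{proof}

\section{Proof of Theorem \ref{t:existence}}

Since $c_1(M)=0$ in Aeppli cohomology, the flow stays in $[\gw_0]$. By Corollary \ref{c:time}, the solutions starting at $\gw_0$ and at $\gw_t$ have the same maximal existence time. That time must therefore be infinite.

\subsection{Steady solitons}

Condition (2) implies (3) by \eqref{f:segment}, with or without automorphisms.

Assume (3) for $\sigma_t^*\gw_t$. Apply Theorem \ref{t:apriori} with $h_t=(\sigma_t^{-1})^*\gw_0$. The metrics $\sigma_t^*\gw_t$ then lie in $[\gw_0]$, are uniformly positive, and are bounded in $C^\infty$.

Write $\del_t\gw|_{t=0}=\DD\gamma_0$, and evolve $\gamma_0$ by \eqref{f:linear}. Both $\del_t\gw_t$ and $\DD\gamma_t$ solve the linearized flow, so they agree. By Lemma \ref{l:decay}, there is a sequence of times along which $\sigma_t^*(\gw_t,Z_t)$ converges smoothly to a pair $(\gw_*,V)$ with
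\[
-\rho_B^{1,1}(\gw_*)=L_V\gw_*,\qquad L_VJ=0 .
\]
So $\gw_*$ is a steady soliton. It lies in $[\gw_0]$ because $\DD$ has closed image.

Conversely, let $\gw_*\in[\gw_0]$ be a steady soliton, and let $\varphi_t$ be the flow of its vector field. Then $\varphi_t^*\gw_*$ is a solution with bounded geometry, and each $\varphi_t$ preserves $[\gw_0]$. By Theorem \ref{t:asymptotic}, the metrics $\varphi_{-t}^*\gw_t\in[\gw_0]$ are bounded in $C^\infty$. The right inverse of $\DD$ gives (2), with $\sigma_t=\varphi_{-t}$. This proves the last sentence of the theorem.

\subsection{Main proof}

\begin{proof}[Proof of Theorem \ref{t:existence}]
The preceding argument with $V=0$ shows that (1) implies (2). It remains to show that (3) implies (1) and convergence.

Under (3), the same argument shows that $\{\gw_t\}$ is precompact in the space of smooth metrics. It also gives a sequence $\gw_{t_j}$ converging to a steady soliton $(\gw_*,V)$ in $[\gw_0]$. We show that $L_V\gw_*=0$.

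Let $\mathsf K$ be the identity component of the group of holomorphic isometries of $\gw_*$. After averaging, we may assume that $V$ is $\mathsf K$-invariant. By Corollary \ref{c:time}, the solution $\varphi_t^*\gw_*$ stays at bounded distance from $\gw_t$, and hence from $\gw_*$. By Lemma \ref{l:area}(3), the maps $\varphi_t$ are uniformly bi-Lipschitz. So their closure in $\Aut(M,J)$ is a compact torus $\mathbb T$.

This torus commutes with $\mathsf K$. Hence $\mathsf K'=\mathsf K\mathbb T$ is a compact connected group, and it preserves $[\gw_0]$. Average $\gw_*$ over $\mathsf K'$, and run the flow from the resulting metric. This solution is $\mathsf K'$-invariant. Apply Theorem \ref{t:asymptotic}(1) with $\til\gw_t=\varphi_t^*\gw_*$. Along a subsequence, the invariant solution converges to a metric $\gw'$, and $\psi_t\circ\varphi_{-t}$ converges to a biholomorphism that pulls $\gw'$ back to $\gw_*$.

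Since $\gw'$ is $\mathsf K'$-invariant, it follows that $\dim\mathsf K'\le\dim\mathsf K$. Thus $\mathsf K'=\mathsf K$, and $V$ is a Killing field. So $\rho_B^{1,1}(\gw_*)=0$, which proves (1).

Finally, \eqref{f:segment} and the right inverse of $\DD$ give $\dd(\gw_{t_j},\gw_*)\to0$. Since $\gw_*$ is a fixed point, Corollary \ref{c:time} gives $\dd(\gw_t,\gw_*)\to0$. By Lemma \ref{l:area}(1), every subsequential smooth limit of $\gw_t$ equals $\gw_*$. Hence the flow converges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:proper}]
The functional $\lambda$ is nondecreasing along pluriclosed flow \cite{ST3}. A solution starting in the given superlevel set therefore stays in it, and so satisfies (3) modulo automorphisms. Apply Theorem \ref{t:existence}.
\end{proof}

\end{document}
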